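\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\mmod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\bfk}{\mathbf k}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bfy}{\mathbf y}
\newcommand{\dbN}{\mathbb N}
\newcommand{\dbZ}{\mathbb Z}
\newcommand{\dbH}{\mathbb H}
\newcommand{\calF}{\mathcal F}
\newcommand{\calS}{\mathcal S}
\newcommand{\calU}{\mathcal U}
\newcommand{\SL}{\mathrm{SL}_2(\dbZ)}
\newcommand{\Kl}{\mathrm{Kl}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Waring's problem]{On Waring's problem: Golubeva's method\\ without iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}
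\begin{abstract}
We give a short unconditional proof of Wooley's theorem on sums of two squares, two cubes and
higher powers. It shows that two higher powers always suffice, and that one suffices if its
exponent is odd.
\end{abstract}
\maketitle

\section{Introduction}
Fix $t\ge 1$ and integers $2\le k_1\le\ldots\le k_t$. We ask whether every large natural number
$n$ can be written as
\begin{equation}\label{1.1}
x_1^2+x_2^2+x_3^3+x_4^3+\sum_{j=1}^t y_j^{k_j}=n,
\end{equation}
with $\bfx\in\dbN^4$ and $\bfy\in\dbN^t$. When $k_1^{-1}+\ldots+k_t^{-1}\le\frac13$, the
reciprocals of the exponents in \eqref{1.1} add up to at most $2$, and the convexity barrier
rules out the circle method. Wooley \cite{Woo2013} treated many such cases by means of ternary
quadratic forms. For some of them, including $\bfk=(6,6)$, he assumed the Riemann Hypothesis for
all Dirichlet $L$-functions (GRH). Our purpose is to prove his theorem by a simpler argument,
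which also gives more. Here are two examples.

\begin{theorem}\label{theorem1.1}
Every sufficiently large natural number can be written in each of the forms
$$x_1^2+x_2^2+x_3^3+x_4^3+x_5^6+x_6^6\quad\text{and}\quad x_1^2+x_2^2+x_3^3+x_4^3+x_5^5,$$
with all $x_i\in\dbN$.
\end{theorem}

The case $\bfk=(3)$ of \eqref{1.1} was settled by Linnik \cite{Lin1972} and Hooley
\cite{Hoo1981}, and the cases $\bfk=(4,14,4k+1)$ and $(4,16,4k+1)$ by Golubeva
\cite{Gol1996,Gol2008}. To describe later work, put
$$\gamma(\bfk)=\prod_{j=1}^t\Bigl(1-\frac1{k_j}\Bigr)\quad\text{and}\quad
\widetilde\gamma(\bfk)=\Bigl(1-\frac1{k_t}\Bigr)\prod_{j=1}^{t-2}\Bigl(1-\frac1{k_j}\Bigr).$$
Wooley's main theorem \cite[Theorem 1.2]{Woo2013} states that \eqref{1.1} is soluble for all
large $n$ in each of the following cases:
\begin{itemize}
\item[(a)] $\gamma(\bfk)<\frac{12}{17}$, and GRH holds;
\item[(b)] $t\ge2$ and $\widetilde\gamma(\bfk)<\frac{74}{105}$;
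\item[(c)] $\gamma(\bfk)<\frac{74}{105}$, and some $k_j$ is odd.
\end{itemize}
Waibel \cite{Wai2018} raised $\frac{12}{17}$ to $\frac{28}{39}$ and $\frac{74}{105}$ to
$\frac{58}{81}$, by inserting sharper bounds for Fourier coefficients into the same argument.
After preparations in \S2, we prove the following result in \S3. It contains Theorem
\ref{theorem1.1}.

\begin{theorem}\label{theorem1.2}
Suppose that $t\ge2$, or that $k_1$ is odd, or that $k_1=2$. Then for every sufficiently large
$n$, the equation \eqref{1.1} has a solution with $\bfx\in\dbN^4$ and $\bfy\in\dbN^t$.
\end{theorem}

If $t=1$ and $\gamma(\bfk)<\frac{12}{17}$, then $k_1$ is $2$ or $3$. Since
$\frac{74}{105}<\frac{12}{17}$, we recover the whole of Wooley's theorem.

\begin{corollary}\label{corollary1.3}
In each of the cases {\rm(a)}, {\rm(b)} and {\rm(c)}, every sufficiently large $n$ has a
representation \eqref{1.1} in natural numbers. In case {\rm(a)}, GRH is not needed.
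\end{corollary}

The exponents left out of Theorem \ref{theorem1.2} are dealt with conditionally in \S4.

\begin{theorem}\label{theorem1.4}
On GRH, the conclusion of Theorem \ref{theorem1.2} holds also when $t=1$ and $k_1$ is any even
exponent.
\end{theorem}

Thus the Ramanujan Conjecture may be dropped from \cite[Theorem 1.5]{Woo2013}. Theorems
\ref{theorem1.2} and \ref{theorem1.4} give the conclusions which are derived, in the last
paragraph of \cite{Woo2013}, from a hypothetical estimate for ternary forms.

The proof in \cite{Woo2013} quotes a theorem of Golubeva \cite[Theorem 2]{Gol2008}, which
depends on the estimates of Iwaniec \cite{Iwa1987} and Duke \cite{Duk1988}. It then eliminates
the $y_j$ inductively, with a new auxiliary prime at each stage, and it calls on an effective
Chebotarev theorem and on primes in progressions to large moduli. None of this is used here.
We make one substitution, involving one auxiliary prime, and the classical bound for a single
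Kloosterman sum takes the place of the Duke--Iwaniec estimates.

The framework is not new. Pairing the two cubes is an idea of Linnik \cite{Lin1943}. Choosing the
$y_j$ to create a common factor, and then forcing a square factor into the number to be
represented, are ideas of Golubeva \cite{Gol1996,Gol2008}, developed in \cite{Woo2013}. Our
treatment of the theta series also follows the outline of \cite{Gol2008,Wai2018}. What we add is
a different use of the common factor, which we now describe.

\section{Golubeva's method: the ternary form}
Suppose that $\bfy$ has been chosen so that $n-\sum_j y_j^{k_j}=w^6m$. In view of the identity
\begin{multline}\label{2.1}
(wz_1)^2+(wz_2)^2+(w^2B+z_0)^3+(w^2B-z_0)^3\\
=w^2(z_1^2+z_2^2+6Bz_0^2)+2w^6B^3,
\end{multline}
we wish to solve
\begin{equation}\label{2.2}
z_1^2+z_2^2+6Bz_0^2=N,
\end{equation}
where $N=w^4(m-2B^3)$. To keep the cubes positive we take $B\asymp m^{1/3}$, and within this
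range we can make $m-2B^3$ divisible by a square almost as large as $B$. Then $N\asymp w^4B^3$,
and $N$ is a square times an integer $T$ not much larger than $B^2$. By the next theorem, this is
enough even if $w$ is a very small power of $n$. In the earlier work the cubes are centred at
$w^6B$ rather than $w^2B$. That makes $B$ smaller, but it gives up the square factor $w^4$
of $N$.

\begin{theorem}\label{theorem2.1}
Given $\delta>0$, there is a number $C(\delta)$ with the following property. Let $B,N\in\dbN$,
with $B$ odd, and suppose that
\begin{itemize}
\item[(i)] $(N,6B)=1$ and $N\equiv2\mmod3$;
\item[(ii)] $N=Tp^{2h}$, where $p$ is prime and $T,h\in\dbN$;
\item[(iii)] $N^{1-\delta}>C(\delta)B(B^2+T)$.
\end{itemize}
Then \eqref{2.2} has a solution with $z_0\in\dbZ$ and $z_1,z_2\in\dbN$.
\end{theorem}

In this section $\eps$ is an arbitrarily small positive number, not always the same, and
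implicit constants depend only on $\eps$. Put $D=6B$ and $\Gamma=\Gamma_0(4D)$. Write
$\tau=x+iy$ for a point of the upper half-plane $\dbH$, and set $e(\tau)=e^{2\pi i\tau}$,
$$\theta(\tau)=\sum_{l\in\dbZ}e(l^2\tau)\quad\text{and}\quad
\Theta(\tau)=\theta(\tau)^2\theta(D\tau).$$
We write $\widehat g(l)$ for the coefficient of $e(l\tau)$ in $g$, so that $\widehat\Theta(N)$
counts the integral solutions of \eqref{2.2}. For $\sigma\in\Gamma$ one has
$\Theta(\sigma\tau)=J(\sigma,\tau)\Theta(\tau)$. If $\sigma$ has lower row $(c,d)$ with $c>0$,
then
$$J(\sigma,\tau)=\nu(c,d)(c\tau+d)^{3/2},\qquad \nu(c,d)=\iota_d\leg{cD}{d},$$
where $\iota_d$ is $1$ or $i$ according as $d\equiv1$ or $3\mmod4$ (see \cite{Shi1973}). Let
$\calS$ be the space of cusp forms with automorphy factor $J$, with inner product
$$\langle f,g\rangle=\int_{\Gamma\backslash\dbH}f\overline g\,y^{3/2}\,d\mu,
\qquad d\mu=y^{-2}\,dx\,dy.$$
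We use three standard facts, all of which are also set out in \cite{Wai2018}.

\smallskip
\noindent(A) \emph{Siegel's formula} (\cite{Sie1935}, \cite[Korollar 1]{SP1984}). One has
$\Theta=E+f$, where $f\in\calS$, the form $E$ is orthogonal to $\calS$, and
$$\widehat E(N)=2\pi(N/D)^{1/2}\prod_\ell\rho_\ell.$$
The product runs over the primes in increasing order, and $\rho_\ell$ is the limit, as
$a\to\infty$, of $\ell^{-2a}$ times the number of solutions of \eqref{2.2} modulo $\ell^a$.

\smallskip
\noindent(B) \emph{Shimura's lift and the eigenvalue bound in weight $2$}
(\cite{Shi1973,Cip1983,Del1974}; see \cite[\S2]{Wai2018}). Let $\calU\subseteq\calS$ be the span
of the unary theta series. The coefficients of a form in $\calU$ are supported on the integers
$al^2$ with $a\mid D$. For each prime $p\nmid D$, the space $\calU^\perp$ has an orthonormal
basis of forms $\varphi$ satisfying
$$\widehat\varphi(p^2l)+\leg{-Dl}{p}\widehat\varphi(l)+p\,\widehat\varphi(l/p^2)
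=\lambda_\varphi\widehat\varphi(l)\qquad(l\in\dbN),$$
with $-2\sqrt p\le\lambda_\varphi\le2\sqrt p$. Here $\widehat\varphi(l/p^2)=0$ if $p^2\nmid l$.

\smallskip
\noindent(C) \emph{The Weil--Sali\'e bound} (see \cite[Lemma 4]{Wai2018}). If $c,T\in\dbN$ and
$4D\mid c$, then
$$\Kl(T;c):=\sum_{\substack{a,d\mmod c\\ ad\equiv1\mmod c}}\overline{\nu(c,d)}\,
e\Bigl(\frac{T(a+d)}c\Bigr)\ll(T,c)^{1/2}c^{1/2+\eps}.$$

\smallskip
We need two estimates for cusp forms. The first is a special case of \cite[Theorem 2]{Wai2022},
and is due to Golubeva \cite{Gol2008} when $B$ is prime. The second is the weight $\frac32$
version of the usual consequence of Petersson's formula (compare
\cite[Corollary 14.24]{IK2004}). We include direct proofs for completeness.

\begin{lemma}\label{lemma2.2}
The cusp form $f$ in {\rm(A)} satisfies $\|f\|^2\ll D^{1/2+\eps}$.
\end{lemma}

\begin{proof}
Let $\calF$ be the standard fundamental domain for $\SL$, let $\sigma$ run over
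$\Gamma\backslash\SL$, and for $g\in\{\Theta,f\}$ put
$$g^*(\tau)=\sum_\sigma(\im\sigma\tau)^{3/2}|g(\sigma\tau)|^2.$$
Write $W=1+y/D$. Since $\|f\|^2=\langle\Theta,f\rangle$, Cauchy's inequality gives
\begin{equation}\label{2.3}
\|f\|^4\le\int_\calF f^*W\,d\mu\int_\calF\Theta^*W^{-1}\,d\mu.
\end{equation}

As $f^4$ is a cusp form of weight $6$ on $\Gamma$, the expansion of $f$ at each cusp is a power
series in $e(\tau/(16D))$ with no constant term. Also $f^*$ has period $1$. By Parseval's
identity, therefore, $\int_{-1/2}^{1/2}f^*\,dx$ is a sum of non-negative multiples of functions
$y^{3/2}e^{-\alpha y}$ with $\alpha\gg1/D$. Integration by parts shows that
$$\alpha\int_1^\infty(y-1)y^{-1/2}e^{-\alpha y}\,dy\le\int_1^\infty y^{-1/2}e^{-\alpha y}\,dy.$$
Hence the first integral in \eqref{2.3} is $O(\|f\|^2)$.

For the second, let $H(\tau)$ be the largest imaginary part in the $\SL$-orbit of $\tau$, so that
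$H(\tau)>\frac12$. Since $\theta^4$ is a modular form of weight $2$ on $\Gamma_0(4)$, we have
$y|\theta(\tau)|^4\ll H(\tau)$ throughout $\dbH$. Thus, for $\tau\in\calF$,
$$\Theta^*(\tau)\ll D^{-1/2}y\sum_\sigma H(D\sigma\tau)^{1/2}.$$
Now $H(D\sigma\tau)=\im M\tau$ for some matrix $M$ in the class
$\SL\bigl(\begin{smallmatrix}D&0\\0&1\end{smallmatrix}\bigr)\sigma$. This class determines
$\Gamma_0(D)\sigma$, and so arises from four cosets $\Gamma\sigma$. Write the lower row of $M$ as
$(rc,rd)$, with $r\ge1$ and $(c,d)=1$. Then $r\mid D$ and $\im M\tau=Dy/(r|c\tau+d|)^2$. The
lower row and the determinant fix the upper row up to a multiple of $(c,d)$, so a given lower row
occurs in at most $r$ classes. It follows that
$$\sum_\sigma H(D\sigma\tau)^{1/2}\le4\sum_{r\mid D}\
\sum_{\substack{(c,d)=1\\ |c\tau+d|^2\le2Dy}}\frac{(Dy)^{1/2}}{|c\tau+d|}
\ll D^\eps\bigl((Dy)^{1/2}+D\bigr).$$
In the last step we separated the two terms with $c=0$, and summed the rest dyadically, noting
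that $O(R^2/y)$ pairs with $c\ne0$ satisfy $|c\tau+d|\le R$. Consequently
$\Theta^*\ll D^{1/2+\eps}yW^{1/2}$ on $\calF$, and the second integral in \eqref{2.3} is
$$\ll D^{1/2+\eps}\int_{1/2}^\infty y^{-1}(1+y/D)^{-1/2}\,dy\ll D^{1/2+2\eps}.$$
The lemma follows.
\end{proof}

\begin{lemma}\label{lemma2.3}
If $g\in\calS$ and $(T,D)=1$, then
$$|\widehat g(T)|^2\ll\|g\|^2\,T^{1/2+\eps}\bigl(1+T^{1/2}/D\bigr).$$
\end{lemma}

\begin{proof}
Let $\Psi(\tau)=e(Tx)$ when $1\le Ty\le2$, and $\Psi(\tau)=0$ otherwise. With $\Gamma_\infty$ the
stabiliser of $\infty$ in $\Gamma$, form the incomplete Poincar\'e series
$$P(\tau)=\sum_{\sigma\in\Gamma_\infty\backslash\Gamma}
\frac{|J(\sigma,\tau)|}{J(\sigma,\tau)}\Psi(\sigma\tau).$$
This is bounded, and it transforms under $\Gamma$ in the same way as $y^{3/4}g$. If $F$ is either
of these two functions, unfolding gives
\begin{equation}\label{2.4}
\int_{\Gamma\backslash\dbH}F\overline P\,d\mu
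=\int_{1/T}^{2/T}\int_0^1F(\tau)e(-Tx)\,dx\,\frac{dy}{y^2}.
\end{equation}
For $F=y^{3/4}g$, the right side is a positive absolute constant times $T^{1/4}\widehat g(T)$.
By Cauchy's inequality,
\begin{equation}\label{2.5}
T^{1/2}|\widehat g(T)|^2\ll\|g\|^2\int_{\Gamma\backslash\dbH}|P|^2\,d\mu.
\end{equation}

Now take $F=P$. The identity coset contributes $1$ to the inner integral in \eqref{2.4}. The
other cosets correspond to the lower rows $(c,d)$ with $c>0$, and for these
$\sigma\tau=a/c-1/(c^2(\tau+d/c))$, where $ad\equiv1\mmod c$. Sorting $d$ into classes modulo $c$
and replacing $x$ by $x-d/c$, we see that they contribute
$$\sum_{\substack{c>0\\4D\mid c}}\Kl(T;c)\int_{-\infty}^\infty
\Bigl(\frac{\tau}{|\tau|}\Bigr)^{-3/2}\Psi\Bigl(\frac{-1}{c^2\tau}\Bigr)e(-Tx)\,dx.$$
The integrand has modulus at most $1$. It vanishes unless $c^2|\tau|^2\le Ty\le2$, which forces
$|x|\le2/c$ and $c\le2T$. Writing $c=4Dl$ and applying (C), we obtain
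$$\int_{\Gamma\backslash\dbH}|P|^2\,d\mu\ll
T+T^{1+\eps}\sum_{l\le T/D}\frac{(T,l)^{1/2}}{(Dl)^{1/2}}
\ll T^{1+2\eps}\bigl(1+T^{1/2}/D\bigr).$$
Together with \eqref{2.5}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2.1}]
We take $C(\delta)\ge6$, so that $D\le N$. By increasing $h$ if necessary, we may suppose that
$p^2\nmid T$. Note that $(pT,D)=1$.

We first bound $\widehat E(N)$ from below. Let $\psi=\leg{-4DN}{\cdot}$, a real non-principal
character modulo $4DN$. For an odd prime $\ell$, the number of non-singular solutions of
\eqref{2.2} modulo $\ell$ is $\ell^2+\psi(\ell)\ell$ if $\ell\nmid DN$, is $\ell^2-1$ if
$\ell\mid N$, and is $\ell^2\pm\ell$ if $\ell\mid D$. By Hensel's Lemma,
$\rho_\ell\ge1+\psi(\ell)/\ell$ in the first case and $\rho_\ell\ge1-1/\ell$ in the others. Since
$D\equiv2\mmod4$ and $N$ is odd, there are $z_0\in\{0,1\}$ and $z_2\in\{0,2\}$ with
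$N-z_2^2-Dz_0^2\equiv1\mmod8$. Every integer congruent to $1$ modulo $8$ is a $2$-adic square, so
$\rho_2\ge\frac1{64}$. Siegel's bound $L(1,\psi)\gg(DN)^{-\eps}$ (see
\cite[Chapter 21]{Dav2000}) now gives
\begin{equation}\label{2.6}
\widehat E(N)\gg(N/D)^{1/2}\,\frac{\phi(DN)}{DN}\,L(1,\psi)\gg N^{1/2-\eps}D^{-1/2}.
\end{equation}

Next we bound $\widehat f(N)$. Using (B), write $f=u+\sum_\varphi c_\varphi\varphi$ with
$u\in\calU$. By (i), the integer $N$ is coprime to $D$ and is not a square, so $\widehat u(N)=0$.
The recurrence in (B) shows that
$$\sum_{j\ge0}\widehat\varphi(Tp^{2j})Z^j
=\widehat\varphi(T)\,\frac{1-\leg{-DT}{p}Z}{1-\lambda_\varphi Z+pZ^2}.$$
Both zeros of the denominator have modulus $p^{-1/2}$. Hence
$\widehat\varphi(N)=\xi_\varphi\widehat\varphi(T)$, with $|\xi_\varphi|\le(2h+1)p^{h/2}$. The
form $g=\sum_\varphi c_\varphi\xi_\varphi\varphi$ therefore has $\widehat g(T)=\widehat f(N)$ and
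$\|g\|^2\ll N^\eps p^h\|f\|^2$. Since $p^hT^{1/2}=N^{1/2}$, Lemmata \ref{lemma2.2} and
\ref{lemma2.3} yield
$$|\widehat f(N)|^2\ll N^{1/2+\eps}D^{1/2}\bigl(1+T^{1/2}/D\bigr).$$
Comparing this with \eqref{2.6}, and taking $\eps$ small in terms of $\delta$, we find that
$$\bigl|\widehat f(N)/\widehat E(N)\bigr|^4\ll_\delta N^{\delta-1}B(B^2+T).$$
So (iii) implies that $\widehat\Theta(N)>0$, once $C(\delta)$ is large enough. Finally, any
solution of \eqref{2.2} has $z_1^2+z_2^2\equiv2\mmod3$. Thus $z_1z_2\ne0$, and we may take $z_1$
and $z_2$ positive.
\end{proof}

\section{Golubeva's method: a single step}
Put $K=k_1\cdots k_t$, and let $n$ be large in terms of $\bfk$. Implicit constants may now depend
on $\bfk$. Call a prime $p$ \emph{admissible} if
$$p\equiv-1\mmod{6K},\qquad p\nmid n,\qquad p\le(\log n)^5,$$
and the congruence
\begin{equation}\label{3.1}
y_1^{k_1}+\ldots+y_t^{k_t}\equiv n\mmod p
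\end{equation}
is soluble.

\begin{lemma}\label{lemma3.1}
If $t\ge2$, or if $k_1$ is odd, then there is an admissible prime.
\end{lemma}

\begin{proof}
By the Prime Number Theorem for the fixed modulus $6K$, the product of the primes
$p\le(\log n)^5$ with $p\equiv-1\mmod{6K}$ exceeds $n$. So one of them does not divide $n$. For
this prime $(k_j,p-1)=(k_j,2)$. Hence every square modulo $p$ is a $k_j$-th power, and when $k_j$
is odd so is every residue. As every residue is a sum of two squares, \eqref{3.1} is soluble in
both cases.
\end{proof}

\begin{lemma}\label{lemma3.2}
If there is an admissible prime $p$, then \eqref{1.1} has a solution in natural numbers.
\end{lemma}

\begin{proof}
We first choose $\bfy$. Let $w$ be the least power of $p$ exceeding $n^{1/(7K)}$, so that
$w=n^{1/(7K)+o(1)}$. Since $p\nmid Kn$, any solution of \eqref{3.1} is non-singular. By Hensel's
Lemma and the Chinese Remainder Theorem, we can therefore solve
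$$y_1^{k_1}+\ldots+y_t^{k_t}\equiv n-w^6\mmod{2pw^6}$$
with $1\le y_j\le2pw^6$. The left side is at most $n^{6/7+o(1)}$. Thus
\begin{equation}\label{3.2}
n-\sum_{j=1}^ty_j^{k_j}=w^6m,\quad\text{with}\quad m\equiv1\mmod{2p}
\quad\text{and}\quad m\asymp n/w^6.
\end{equation}

We next choose $B$. Put $X=m^{1/3}$. As $K\ge2$, we have $(X/w)^3\gg n/w^9\ge n^{1/3}$, so
$X/w>p^2$. Let $q$ be the largest power of $p^2$ not exceeding $X/w$. Since $p\equiv2\mmod3$,
cubing permutes the reduced residues modulo $q$. The conditions
\begin{equation}\label{3.3}
2B^3\equiv m\mmod q,\qquad B\equiv1\mmod2,\qquad m+B\equiv2\mmod3
\end{equation}
therefore define one residue class modulo $6q$. In this class $p\nmid B$ and $3\nmid(B,m)$. No
prime factor of $m$ other than $3$ divides $6q$. By inclusion and exclusion over these primes,
the number of $B$ in the class with
\begin{equation}\label{3.4}
\tfrac12X<B\le\tfrac34X\quad\text{and}\quad(B,m)=1
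\end{equation}
is at least
$$\frac{X}{24q}\cdot\frac{\phi(m)}m-2^{\omega(m)},$$
where $\omega(m)$ counts the distinct prime factors of $m$. This is positive, because
$X/q\ge w>n^{1/(7K)}$, while $m/\phi(m)$ and $2^{\omega(m)}$ are $n^{o(1)}$. Fix one such $B$.

We now apply Theorem \ref{theorem2.1}, with
$$N=w^4(m-2B^3)\quad\text{and}\quad T=(m-2B^3)/q.$$
From \eqref{3.4} we have
\begin{equation}\label{3.5}
\tfrac5{32}m\le m-2B^3<6B^3.
\end{equation}
The integer $N$ is odd and coprime to $B$, and $N\equiv m+B\equiv2\mmod3$. This is condition (i).
Condition (ii) holds because $T\in\dbN$ and $w^4q$ is a power of $p^2$. Moreover $q>X/(p^2w)$, so
$T<p^2wX^2\le w^3X^2$. Since $N\le n$, it follows that
$$B(B^2+T)\le2w^3m\le13N/w\le13N^{1-1/(7K)}.$$
As $N\ge w^4$ is large, condition (iii) holds with $\delta=1/(8K)$.

Hence \eqref{2.2} has a solution with $z_1,z_2\in\dbN$. By \eqref{3.5} we have
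$6Bz_0^2\le N<6w^4B^3$, so that $|z_0|<w^2B$. The integers
$$x_1=wz_1,\quad x_2=wz_2,\quad x_3=w^2B+z_0,\quad x_4=w^2B-z_0$$
are thus positive, and \eqref{2.1} shows that
$$x_1^2+x_2^2+x_3^3+x_4^3=w^2N+2w^6B^3=w^6m.$$
By \eqref{3.2}, this is \eqref{1.1}.
\end{proof}

These two lemmata prove Theorem \ref{theorem1.2}, except when $t=1$ and $k_1=2$. In that case,
note that $0$ and all odd residues are cubes modulo $8$. So we may choose $1\le x_3,x_4\le8$ with
$n-x_3^3-x_4^3\equiv3\mmod8$. By Gauss's three squares theorem this number is a sum of three
squares, which must be odd and hence positive. This completes the proof of Theorem
\ref{theorem1.2}, and with it those of Theorem \ref{theorem1.1} and Corollary \ref{corollary1.3}.

\section{Consequences of the Generalised Riemann Hypothesis}
To prove Theorem \ref{theorem1.4}, it is enough by Lemma \ref{lemma3.2} to find an admissible
prime when $t=1$. Let $\chi=\leg{4n}{\cdot}$, an even real character modulo $4n$, and put
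$Y=(\log n)^5$. As in the proof of Lemma \ref{lemma3.1}, any prime $p\le Y$ with
$p\equiv-1\mmod{6K}$ and $\chi(p)=1$ is admissible. By orthogonality,
\begin{multline}\label{4.1}
\sum_{\substack{p\le Y\\ p\equiv-1\mmod{6K}}}\bigl(\chi(p)+\chi(p)^2\bigr)\log p\\
=\frac1{\phi(6K)}\sum_{\psi\mmod{6K}}\psi(-1)\sum_{j=1}^2\sum_{p\le Y}\psi\chi^j(p)\log p.
\end{multline}
On GRH, the innermost sum is $O(Y^{1/2}\log^2(nY))$, apart from a main term $Y$ when $\psi\chi^j$
is principal (see \cite[Chapter 20]{Dav2000}). Whenever a main term occurs we have $\psi(-1)=1$,
because $\chi$ is even. One does occur when $\psi$ is principal and $j=2$. Hence \eqref{4.1} is
at least $Y/\phi(6K)-O((\log n)^{9/2})$, which is positive for large $n$. So an admissible prime
exists, and Theorem \ref{theorem1.4} follows.

\end{document}
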